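# Kähler and Bohr–Sommerfeld quantization agree on compact hyperkähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a polarized irreducible hyperkähler manifold with a special Lagrangian fibration obtained by hyperkähler rotation. We prove that, at every level, the number of Bohr–Sommerfeld fibres equals the dimension of the space of holomorphic sections. As the fibres collapse, their Lagrangian states form an asymptotically orthonormal basis. The dimension and the singular fibres are arbitrary. The main tool is a comparison of the Ricci-flat and semi-flat metrics that holds up to the singular fibres.

## 1. Introduction

Tiba [Ti] studies holomorphic sections near one smooth Bohr–Sommerfeld Lagrangian as a Kähler polarization degenerates to a real one. The global question behind his work is whether quantization is independent of the polarization. For a Lagrangian fibration of a polarized Kähler manifold, it has two parts.

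1. Does the number of Bohr–Sommerfeld fibres equal the dimension of the space of holomorphic sections? This is Tyurin's *numerical quantization problem* [Ty1].
2. Do the Lagrangian states [BPU] of these fibres form a basis that converges to the real quantization? (Compare [Ty2].)

**Previous results.** The count is known when there are no singular fibres [An, HKY], and for explicit systems such as toric, Gelfand–Cetlin and Goldman systems [GS, JW]. Convergence theorems are known for abelian varieties, toric varieties, flag manifolds and nonsingular fibrations [BMN, BFMN, HK, HY].

For singular special Lagrangian fibrations, the best results I know concern K3 surfaces. Tyurin obtained the count there [Ty1]. Hattori [Ha] proved convergence when all 24 singular fibres are nodal, using the Gross–Wilson gluing construction [GW]. I know of no earlier result for general hyperkähler fibrations in higher dimension.

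**Setting.** Let $(M,g_1)$ be a compact irreducible hyperkähler manifold of real dimension $4n$. Let $\kappa_1$ be its Kähler form for the complex structure $I$. Put $\Omega=\omega_J+i\omega_K$ and $\omega=\operatorname{Re}\Omega$. Let
$$\Pi:(M,I)\to B$$
be a holomorphic Lagrangian fibration onto a normal projective variety, with connected fibres $F_b$. These fibres are special Lagrangian for $(J,\omega)$.

Let $(L,\nabla)$ be a Hermitian line bundle with curvature $-i\omega$. Call $b$ a *Bohr–Sommerfeld point* if $L|_{F_b}$ has a continuous unit section $\zeta_b$ that is parallel on the regular part of the reduced fibre. Write $BS(L)$ for the set of these points.

**Theorem A.** *For every $k\ge1$, the set $BS(L^k)$ is finite, and*
$$\#BS(L^k)=\dim H^0((M,J),L^k).$$

Thus each Bohr–Sommerfeld fibre contributes exactly one state, however singular it is.

Engel and Mauri [EM, Cor. 1.4] showed that if $(X_t,H)$ is a polarized maximal degeneration of irreducible hyperkähler manifolds with $b_2\ge5$, then $X_t$ carries such a fibration for all small $t$. Theorem A therefore solves the numerical quantization problem for all of these fibrations.

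To state the convergence theorem, let $\omega_B$ be a multiple of a Fubini–Study form. Normalize it by $2q(\kappa_1,\Pi^*\omega_B)=q(\kappa_1)$, where $q$ is the Beauville–Bogomolov form. For $0<s\le1$, let $\kappa_s$ be the Ricci-flat Kähler form in the class
$$s[\kappa_1]+c_s[\Pi^*\omega_B],\qquad c_s=s^{-1}-s .$$
The volume is constant, so the associated metric $g_s$ is hyperkähler with the same $\Omega$. Define $J_s$ by $\omega=g_s(J_s\cdot,\cdot)$. This is the standard large complex structure limit of [GW, GTZ]. The data $\omega,L,\nabla,\Pi$ and the Riemannian measure $\mu$ do not depend on $s$.

Put $\mathcal H_s=H^0((M,J_s),L)$. For $b\in BS(L)$, the *Lagrangian state* of $F_b$ is the element of $\mathcal H_s$ representing the functional $\sigma\mapsto\int_{F_b}(\sigma/\zeta_b)\,d\mathrm{vol}_{g_s}$. For a smooth fibre it is a multiple of Tiba's section $s_{f,k}$ with $f=1$, $k=1$.

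**Theorem B.** *For small $s$ the Lagrangian states are nonzero. Let $\vartheta_{b,s}$ be their $L^2$-normalizations. As $s\to0$:*

1. *The $\vartheta_{b,s}$ form a basis of $\mathcal H_s$, and $(\vartheta_{b,s},\vartheta_{b',s})\to\delta_{bb'}$.*
2. *There are a neighbourhood $U_b$ of $F_b$, a function $\phi_b$ and a unit section $\mathbf e_b$, all independent of $s$, and phases $u_{b,s}$, such that*
$$\big\|\vartheta_{b,s}-u_{b,s}N_{b,s}^{-1/2}\,1_{U_b}e^{-\phi_b/s}\mathbf e_b\big\|_{L^2}\to0,\qquad N_{b,s}=\int_{U_b}e^{-2\phi_b/s}d\mu .$$
*Here $\phi_b$ and $\mathbf e_b$ are defined off a divisor. The function $\phi_b$ is fibrewise constant, tends to $0$ at $F_b$, and has a positive lower bound outside each neighbourhood of $F_b$.*
3. *For $b,b'\in BS(L)$, we have $N_{b',s}^{1/2}\vartheta_{b,s}\to\delta_{bb'}\zeta_{b'}$ uniformly on $F_{b'}$.*

For nodal K3 fibrations, Hattori also treats higher eigenvalues and more general families of Kähler classes. We do not address those here.

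Choose a hypersurface $\Sigma=\{P=0\}\subset B$ containing the singular points of $B$ and the critical values of $\Pi$. A superscript $\circ$ denotes removal of $\Sigma$ or its preimage. Put $\lambda=-\log|P|^2_{FS}$, with $P$ scaled so that $\lambda\ge1$.

**Theorem C.** *On $M^\circ$ there are semi-flat forms $\kappa_s^{\rm sf}$ such that*
$$\kappa_s=\kappa_s^{\rm sf}+i\partial\bar\partial v_s,\qquad |v_s|\le Cs\lambda^2 .$$
*For $s\le1/2$, every fibre $F_b$ has intrinsic $g_s$-diameter at most $C_b\sqrt s\,|\log s|^3$.*

A logarithmic factor already occurs for nodal elliptic fibres [GW]. For diameter bounds for fibres with canonical singularities over a curve, see [Li2].

## 2. Standard tools

Constants do not depend on $s$, and $s$ is small whenever $\log s$ appears. We omit $\Pi^*$ from the notation. The operator $i\partial\bar\partial$ always refers to $I$, and $\Delta=\operatorname{tr}_{\kappa_s}i\partial\bar\partial$. We write $\mathbb B(q,r)$ for $g_s$-balls and $\operatorname{avg}$ for mean values.

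**The fibration** [Ma, HM]. Smooth fibres are abelian varieties, polarized by a multiple of $[\kappa_1]$. Every component of every fibre is Lagrangian of complex dimension $n$. By resolution and Sard's theorem, $\Omega$ vanishes on every subanalytic chain in a fibre. We use triangulation, local conic structure, slicing and Stokes' theorem for subanalytic sets and chains (see [Hd]).

**Collapsing** [To, Thm. 1.1 and Lemma 3.1]. In our scaling,
$$\omega_B\le Cs\,\kappa_s,\qquad \operatorname{diam}(M,g_s)\le Cs^{-1/2}.\tag{2.1}$$
Bishop–Gromov gives $\mu(\mathbb B(q,r))\ge c(r\sqrt s)^{4n}$ for $r\le1$. Since $e^{c\lambda}$ is integrable for some $c>0$, it follows that
$$\operatorname{avg}_{\mathbb B(q,r)}\lambda^2\le C|\log s|^2\qquad(r\ge\sqrt s).\tag{2.2}$$

**Ricci-flat manifolds.** Volume doubling and the Poincaré inequality on balls hold with dimensional constants. So do the following consequences of Moser iteration [SC], for $A\geq 0$ and functions on $\mathbb B(q,4r)$:
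$$\Delta f\ge-A\ \Longrightarrow\ \sup_{\mathbb B(q,r)}f\le C\big(\operatorname{avg}_{\mathbb B(q,2r)}|f|+Ar^2\big),\tag{2.3}$$
$$f\ge0,\ \Delta f\le A\ \Longrightarrow\ \operatorname{avg}_{\mathbb B(q,2r)}f\le C\big(f(q)+Ar^2\big).\tag{2.4}$$
There are also cutoffs $0\le\chi_q\le1$, equal to $1$ on $\mathbb B(q,1)$ and supported in $\mathbb B(q,2)$, with $|\Delta\chi_q|\le C$ [CC, Thm. 6.33].

**Holomorphic sections.** The Bochner inequalities for $|\sigma|$ and $|\nabla\sigma|$ (see [DS, §2]), together with (2.3), give
$$\sup_{\mathbb B(q,1)}\big(|\sigma|^2+|\nabla\sigma|^2\big)\le C\operatorname{avg}_{\mathbb B(q,2)}|\sigma|^2\qquad(\sigma\in\mathcal H_s).\tag{2.5}$$
Hörmander's estimate gives, for every Lipschitz section $\Gamma$,
$$\operatorname{dist}_{L^2}(\Gamma,\mathcal H_s)\le C\|\bar\partial_{J_s}\Gamma\|_{L^2}.\tag{2.6}$$
By Kodaira vanishing and Riemann–Roch, $\dim\mathcal H_s$ is independent of $s$.

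## 3. An exact comparison with the semi-flat metric

Over a ball in $B^\circ$, choose a primitive $\theta$ of $\Omega$. Put $Z(p)=[\theta|_{F_p}]\in H^1(F_p,\mathbb C)$ and $x=\operatorname{Re}Z$. For a lift $\tilde u$ of $u\in T_pB$, the Gauss–Manin derivative is
$$dZ(u)=[\iota_{\tilde u}\Omega|_{F_p}]\in H^{1,0}(F_p).\tag{3.1}$$
In particular, $Z$ is holomorphic.

The periods of $x$ are action variables for $\omega$. They are real parts of holomorphic functions, so the torus action they generate preserves $I$, $\Omega$ and $\mu$. Averaging over this action is globally defined on $M^\circ$. We denote it by a superscript $\rm av$.

For $\xi\in H^1(F_p,\mathbb R)$, let $\|\xi\|$ be the length of its invariant representative in the flat metric $\kappa_1^{\rm av}|_{F_p}$. This is the Hodge norm. The formula $|u|_G=\|dx(u)\|$ defines the special Kähler metric $G$ on $B^\circ$ [Fr], with Kähler form $\omega_G$.

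Let $H$ be the $\kappa_1^{\rm av}$-orthogonal complement of the fibres. Let $\kappa_V$ be the form with kernel $H$ that agrees with $\kappa_1^{\rm av}$ on fibres.

**Proposition 3.1.** *The distribution $H$ is Lagrangian, and the metric of*
$$\kappa_s^{\rm sf}=s\kappa_V+s^{-1}\omega_G$$
*is compatible with $\omega$. Moreover, $\kappa_s=\kappa_s^{\rm sf}+i\partial\bar\partial v_s$ on $M^\circ$, where each of $v_s$ and $v_s-sv_1$ has a zero on every fibre.*

*Proof.* Write $\kappa=\kappa_s$. Choose $\rho$ with $\rho^{\rm av}=0$ such that $\beta=\kappa-\kappa^{\rm av}-i\partial\bar\partial\rho$ vanishes on fibres.

We first show that $\beta=0$. Let $X$ be the holomorphic Hamiltonian field of a local holomorphic function on $B^\circ$. The $(0,1)$-form $\iota_X\beta$ is $\bar\partial$-closed and vanishes on fibres. Its coefficients in base coordinates are therefore holomorphic, hence constant, along fibres. They have average zero, so $\iota_X\beta=0$. Since $\beta$ is real and closed, it is invariant. Thus $\beta=\beta^{\rm av}=0$.

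Put $V=\int_F\kappa^n$. Normalize $\rho$ by its fibrewise Monge–Ampère energy:
$$\mathcal E=\frac1{(n+1)V}\,\Pi_*\Big(\rho\sum_{j=0}^n\kappa^j(\kappa^{\rm av})^{n-j}\Big),\qquad v_s=\rho-\mathcal E .$$
The form $\kappa'=\kappa-i\partial\bar\partial v_s=\kappa^{\rm av}+i\partial\bar\partial\mathcal E$ is invariant, and
$$\Pi_*\kappa'^{\,n+1}=\Pi_*\kappa^{n+1},\qquad \Pi_*(\Omega\wedge\kappa'^{\,n})=\Pi_*(\Omega\wedge\kappa^n).\tag{3.2}$$
The first identity follows by applying $i\partial\bar\partial$ to $\mathcal E$. In the second, the difference is $i\partial\bar\partial$ of a fibre integral that vanishes because $\Omega|_F=0$.

For any real $(1,1)$-form $\eta$ that is positive on fibres, and $\eta$-orthogonal lifts $\tilde u,\tilde u'$, we have
$$\Pi_*\eta^{n+1}(u,Iu)=(n+1)\int_F\eta(\tilde u,I\tilde u)\,\eta^n,\qquad \Pi_*(\Omega\wedge\eta^n)(u,u')=\int_F\Omega(\tilde u,\tilde u')\,\eta^n .$$
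The metric of $\eta$ is compatible with $\omega$ exactly when its horizontal spaces are Lagrangian and $\eta(\tilde u,I\tilde u)=|\xi|^2_{\eta|_F}$, where $\xi=\iota_{\tilde u}\omega|_F$. These conditions hold for $\kappa$. In particular,
$$\Pi_*(\Omega\wedge\kappa^n)=0.\tag{3.3}$$

The forms $\xi$ and $I\xi$ are closed on $F$. Hence
$$\int_F|\xi|_\eta^2\,\eta^n=\pm n\int_F\xi\wedge I\xi\wedge\eta^{n-1}$$
has the same value for $\eta=\kappa$ and $\eta=\kappa'$. By (3.2), $\kappa'$ satisfies both compatibility conditions after integration over $F$. Being invariant, it satisfies them pointwise.

Now write
$$\kappa_s=s\kappa_1+c_s\omega_B+i\partial\bar\partial\varphi_s,\qquad \varphi_s\in C^\infty(M).\tag{3.4}$$
Averaging shows that $\kappa'-s\kappa_1^{\rm av}$ is pulled back from $B^\circ$. So $\kappa'$ has horizontal space $H$ and vertical part $s\kappa_V$. Compatibility forces $\kappa'=\kappa_s^{\rm sf}$.

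Finally, the three potentials $0$, $v_1$ and $v_s/s$ all have zero Monge–Ampère energy relative to $\kappa_1^{\rm av}|_F$. The energy is strictly monotone, so the difference of any two has a zero on $F$. ∎

Let $J_s^{\rm sf}$ be the almost complex structure determined by $\omega$ and the semi-flat metric. We record two consequences.

First, a real function $f$ on $B^\circ$ has an invariant vertical Hamiltonian field $X_f$, and $|df|=|X_f|$ in every compatible metric. Therefore
$$\big(|df|^2_{g_s}\big)^{\rm av}=|df|^2_{\rm sf}=s|df|_G^2.\tag{3.5}$$
Take $s=1$ and apply the Nullstellensatz to the minors of $d\Pi$. This gives
$$c\,\omega_B\le\omega_G\le Ce^{C\lambda}\omega_B.\tag{3.6}$$

Second, two $\omega$-compatible metrics can be diagonalized in a common symplectic basis, with relative eigenvalues $\nu_j^{\pm1}$, $1\le j\le2n$. So the *defect*
$$\delta_s:=-\Delta v_s=\operatorname{tr}_{\kappa_s}\kappa_s^{\rm sf}-2n=\tfrac12\sum_j(\nu_j+\nu_j^{-1}-2)$$
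is nonnegative. Suppose a covector $\xi$ has type $(1,0)$ and length $1$ for one of $J_s,J_s^{\rm sf}$. The diagonal form shows that, with type and length taken for the other structure,
$$|\xi^{0,1}|^2\le\delta_s,\qquad|\xi|^2\le2+2\delta_s.\tag{3.7}$$

## 4. The model near an arbitrary fibre

### Period charts

Take the level-three cover of $B^\circ$, extend it over $B$, and resolve. We obtain a proper map $\tilde B\to B$ such that the preimage of $\Sigma$ has normal crossings and the local monodromies are unipotent.

We use the standard normal form for degenerating abelian varieties [Na, Sch]. Each point of $\tilde B$ is the centre of a polydisc with boundary divisor $z_1\cdots z_l=0$. There is a multivalued flat real symplectic frame in which $H^{1,0}=\{(a,\tau a):a\in\mathbb C^n\}$, with
$$\tau=h(z)+\sum_{j=1}^l\frac{\log z_j}{2\pi i}Q_j .$$
Here $h$ is holomorphic and symmetric, and the $Q_j$ are real, symmetric and positive semidefinite. We call this a *period chart*, and take all arguments in $[0,2\pi]$.

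Write $\tau=X+iY$ and $\ell_j=-\log|z_j|$. Rescale so that the chart contains the closed unit polydisc. Then $\operatorname{Im}h>0$ on its distinguished boundary, and hence inside. So
$$Y\asymp 1+\sum\ell_jQ_j,\qquad\lambda\asymp1+\sum\ell_j .$$
The Hodge norm of $\xi=(\xi',\xi'')$ is given by
$$\|\xi\|^2=\xi'^TY\xi'+(\xi''-X\xi')^TY^{-1}(\xi''-X\xi').\tag{4.1}$$
In flat coordinates, therefore,
$$c\lambda^{-1}|\xi|^2\le\|\xi\|^2\le C\lambda|\xi|^2.\tag{4.2}$$
In particular, the flat torus $(F_p,\kappa_1^{\rm av})$ has diameter at most $C\sqrt{\lambda(p)}$.

### A canonical potential

Fix any $b\in B$, and a neighbourhood $U'$ of $F_b$ that deformation retracts onto it. Since $\Omega$ vanishes on chains in $F_b$, it has a smooth primitive $\theta$ on $U'$. After subtracting a closed form, we may assume that $\theta$ has zero integral on every subanalytic $1$-cycle in $F_b$.

Let $D$ be a small connected neighbourhood of $b$ with $U=\Pi^{-1}(D)\Subset U'$. We will shrink $D$ finitely many times. Define $Z$ and $x$ on $D^\circ$ using this $\theta$. A *disc* will mean a holomorphic map from $\{|t|<4\}$ to $(M,I)$.

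**Proposition 4.1.** *There is a smooth function $\phi$ on $D^\circ$ with the following properties.*

(a) *$d\phi=\langle x,dx\rangle$ in the Hodge inner product, and $i\partial\bar\partial\phi=\omega_G$.*

(b) *$\phi\asymp\|x\|^2$, and $\phi\to0$ at $b$. Outside each neighbourhood of $b$, $\phi$ has a positive lower bound.*

(c) *Near the centre of a period chart over $b$, $\phi$ is Lipschitz. The flat coordinates of $x$ tend to $0$ at the centre.*

(d) *For every $q\in U^\circ$ close enough to $F_b$, there is a disc $\gamma$ with $\gamma(0)\in F_b$, $\gamma(1)=q$, $\gamma(t)\in U^\circ$ for $t\ne0$, and*
$$|\gamma'|_{g_1}\le C,\qquad |d(\phi\circ\gamma)|\le C\phi(q).$$

*Proof.* **Step 1: extension.** In a period chart centred over $b$, write $Z=(a,\tau a+w)$. The vectors $a,w$ are single-valued and holomorphic off the divisor. By (3.1),
$$dZ=(da,\tau\,da),\qquad dw=-d\tau\;a.\tag{4.3}$$
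Harmonic forms minimize the $L^2$-norm, so $\|Z\|^2\le C\int_F|\theta|^2_{g_1}\kappa_1^n\le C$. By (4.1), $|a|\le C$ and $|w|\le C\sqrt\lambda$. Thus $a$ and $w$ extend holomorphically.

Equation (4.3) now shows that $a_j:=Q_j^{1/2}a$ is divisible by $z_j$. Consequently $Z$ has a limit at $z=0$, and
$$K:=\bar a^TYa\asymp|a|^2+\sum\ell_j|a_j|^2$$
is Lipschitz.

**Step 2: $a(0)=w(0)=0$.** Let $p(t)$, $0\le t\le\epsilon$, be the image in $B$ of a real segment that starts at $z=0$ and otherwise avoids the divisor. For small $\epsilon$, the compact subanalytic set
$$S=\{(q,t):\Pi(q)=p(t)\}$$
deformation retracts onto $S_0=F_b$.

Given a $1$-cycle $\gamma_\epsilon$ in $S_\epsilon$, choose a subanalytic $2$-chain $\mathcal C$ in $S$ with $\partial\mathcal C=\gamma_\epsilon-\gamma_0$ and $\gamma_0\subset F_b$. For almost every $t$, its slice $\gamma_t$ represents the flat transport of $\gamma_\epsilon$. By Stokes' theorem and the normalization of $\theta$,
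$$\int_{\gamma_t}\theta=\int_{\mathcal C\cap\{0<t'\le t\}}\Omega\longrightarrow0 .$$
So the limit of $Z$ is zero, which gives $a(0)=w(0)=0$.

**Step 3: definition of $\phi$.** The function $K+\operatorname{Im}(\bar a^Tw)$ and the form $w^Tda$ are constant multiples of the symplectic pairings of $Z$ with $\bar Z$ and with $dZ$. They are therefore independent of the frame.

By (4.3), the holomorphic form $w^Tda$ is closed. By Step 2 it vanishes at every point of $\tilde B$ over $b$. Its local primitives that vanish over $b$ therefore glue to a holomorphic function $W$ near that compact set. Put
$$2\phi=K+\operatorname{Im}(\bar a^Tw)-\operatorname{Im}W .$$
Differentiating and using (4.1) and (4.3), we get
$$d\phi=\operatorname{Re}(\bar a^TY\,da)-(\operatorname{Re}w)^T\operatorname{Im}da=\langle x,dx\rangle,$$
$$i\partial\bar\partial\phi=\tfrac i2\,da^T\wedge Y\,d\bar a=\omega_G .$$
The function $\phi$ descends to $D^\circ$. Indeed, it differs from its average over the sheets by a locally constant function that tends to zero over $b$. This proves (a) and (c).

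**Step 4: estimates.** Take the fibre product of $M$ with the period chart over $B$, and resolve the closure of its part over $B^\circ$. By Hironaka's theorem, we can arrange the following. Every point over $z=0$ is the centre of a coordinate ball $\{y\}\subset\mathbb C^{2n}$ in which the $z_j$ $(j\le l)$ and all nonzero components of $a$ and the $a_j$ are monomials times units. Call these *monomial charts*. By properness, finitely many of them, even after shrinking, cover $U^\circ$ near $F_b$.

All these monomials vanish at $y=0$. For small $y$, $|t|<4$, and $f=a$ or $f=a_j$, we obtain
$$|f(ty)|\le C|t||f(y)|,\qquad \Big|\frac d{dt}f(ty)\Big|\le C|f(y)|,\qquad\Big|\frac d{dt}\log z_j(ty)\Big|\le\frac C{|t|}.\tag{4.4}$$
Also $\frac d{dt}h(ty)=O(|y|)$. Integrating (4.3) gives, for $0\le t\le1$,
$$w(ty)=r_0(t)+\sum Q_j^{1/2}r_j(t),\qquad|r_0|\le C|y||a(y)|,\quad|r_j|\le C|a_j(y)| .$$
Integrating $dW=w^Tda$ then gives
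$$|w|^2+|W|\le C\Big(|y||a|^2+\sum|a_j|^2\Big)=o(K)\qquad(y\to0),$$
because every $\ell_j$ tends to infinity. Hence both $2\phi$ and $\|x\|^2$ equal $(1+o(1))K$.

For (d), use the disc $t\mapsto ty$, where $y$ lies over $q$. Put $m(t)=1+|\log|t||$. By (4.4), along this disc
$$\|x\|^2\le C|t|^2m(t)K(y),\qquad\|dx\|^2\le Cm(t)K(y).$$
Now (a) gives $|d(\phi\circ\gamma)|\le CK(y)\le C\phi(q)$.

**Step 5: positivity.** Let $p$ denote affine coordinates on $B$ centred at $b$. By (3.6), $\phi-c|p|^2$ is continuous and plurisubharmonic in a period chart. On the analytic set $\{a=0\}$ we have $\phi=0$. So $-|p|^2$ is plurisubharmonic there, which forces $p$ to be locally constant on that set. Near the centre, $a$ therefore vanishes only over $b$. Since $\phi\ge c|a|^2$, this completes (b). ∎

### Resonant points

Put $\alpha=\operatorname{Re}\theta$. The connection $\nabla^0=\nabla+i\alpha$ is flat on $U'$. Let $\mathcal L_p\subset H^1(F_p,\mathbb R)$ consist of the classes $\xi$ such that $e^{i\xi}$ is the holonomy of $\nabla^0|_{F_p}$. It is a translate of a lattice and is locally constant in $p\in D^\circ$.

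By Fourier series, the connection Laplacian of $L$ on the flat torus $F_p$ has eigenvalues $\|x+\xi\|^2$, $\xi\in\mathcal L_p$. By (4.2) and Proposition 4.1(c), after shrinking $D$,
$$\|x+\xi\|^2\ge c/\lambda\qquad(\xi\in\mathcal L_p\setminus\{0\}).\tag{4.5}$$
Call $b$ *resonant* if $0\in\mathcal L_p$. This does not depend on $p$, because $B$ is normal and so $D^\circ$ is connected.

**Lemma 4.2.** *There are finitely many resonant points. If $b\in BS(L)$, then $\nabla^0$ is trivial on $U'$, and in particular $b$ is resonant.*

*Proof.* Let $b'\in D\setminus\{b\}$. By (4.5) and Proposition 4.1(b), the lowest eigenvalue is at least $c'/\lambda$ near $b'$. If $b'$ were resonant, that eigenvalue would be $O(|t|)$ along a disc given by Proposition 4.1(d) at $b'$. This is impossible, since $\lambda=O(|\log|t||)$ there. Compactness of $B$ gives finiteness.

If $b\in BS(L)$, then $\zeta_b$ pulls back to a parallel section on a resolution of $F_b$. Subanalytic loops in $F_b$ lift piecewise to the resolution, so $\nabla$ has trivial holonomy on them. By the normalization of $\theta$, so does $\nabla^0$. ∎

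Let $\alpha_V$ be the invariant one-form that vanishes on $H$ and represents $x$ on fibres.

**Lemma 4.3.** *Suppose $b$ is resonant. Over each small ball in $D^\circ$ there is a unit frame $\mathbf e$ of $L$ with $\nabla\mathbf e=-i\alpha_V\mathbf e$. It exists on all of $U^\circ$ if $b\in BS(L)$. The section $\Gamma=e^{-\phi/s}\mathbf e$ is $J_s^{\rm sf}$-holomorphic, and $|\nabla\Gamma|^2_{\rm sf}\le Ce^{-\phi/s}$.*

*Proof.* We claim that $\alpha-\alpha_V$ is exact on $U^\circ$. The form $\alpha-\alpha^{\rm av}$ is exact, since its local primitives of average zero glue. Also $\alpha^{\rm av}=\alpha_V+\beta$ for a one-form $\beta$ on $D^\circ$. With $V=\int_F\kappa_1^n$, we have modulo exact forms
$$V\beta=\Pi_*\big(\alpha^{\rm av}\wedge(\kappa_1^{\rm av})^n\big)\equiv\Pi_*\big(\alpha\wedge(\kappa_1^{\rm av})^n\big)\equiv\Pi_*(\alpha\wedge\kappa_1^n).$$
For the last step, write $\kappa_1^n-(\kappa_1^{\rm av})^n=dd^c\Theta$ and integrate by parts. The remaining term is $\Pi_*(\omega\wedge d^c\Theta)=d^c\Pi_*(\omega\wedge\Theta)$, which vanishes because $\omega|_F=0$.

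By the local conic structure, every subanalytic loop $\gamma$ in $D^\circ$ bounds a subanalytic chain $\mathcal C$ in $D^\circ\cup\{b\}$. The $(2n+2)$-chain $\Pi^{-1}(\mathcal C\setminus\{b\})$ has boundary $\Pi^{-1}\gamma$. There is no further boundary, because $F_b$ has real dimension only $2n$. By (3.3),
$$\int_\gamma\Pi_*(\alpha\wedge\kappa_1^n)=\int_{\mathcal C}\Pi_*(\omega\wedge\kappa_1^n)=0 .$$
This proves the claim.

Write $\alpha=\alpha_V+d\psi$, and take $\mathbf e$ to be $e^{i\psi}$ times a $\nabla^0$-parallel unit frame.

Let $E\in H$ satisfy $dx(E)=x$. Then $\alpha_V=\iota_E\omega$, so
$$\alpha_V\circ J_s^{\rm sf}=s^{-1}G(E,\cdot)=d\phi/s .$$
Thus $\nabla\Gamma=-(d\phi/s+i\alpha_V)\Gamma$ has type $(1,0)$. Its squared norm is $2s^{-1}\|x\|^2e^{-2\phi/s}\le Ce^{-\phi/s}$. ∎

## 5. Estimates for the Ricci-flat metric

**Lemma 5.1.** *$|v_s|\le Cs\lambda^2$.*

*Proof.* Let $(F,\eta)$ be a flat complex torus of diameter $d$. Suppose $0\le\eta+i\partial\bar\partial f\le\Lambda\eta$ with $\Lambda\ge2$. We claim that
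$$\operatorname{osc}f\le Cd^2\log\Lambda .$$
Scale so that $d=1$, lift to $\mathbb C^n$, and assume $\max f=f(0)=0$. Then $f+|z|^2$ is plurisubharmonic, so $\int_{|z|<2}e^{-cf}\le C$ by [Hö, Thm. 4.4.5].

Take a minimum point $z_0$ with $|z_0|\le1$. By Jensen's inequality, the mean of $f$ on the ball of radius $\Lambda^{-1/2}$ about $z_0$ is at least $-C\log\Lambda$. By the upper bound on the Laplacian, that mean is at most $f(z_0)+C$. This proves the claim.

Apply it to $f=v_s/s$ and $\eta=\kappa_1^{\rm av}|_F$, for which $d^2\le C\lambda$. For a function $u$ on the base, (2.1) and (3.6) give
$$|X_u|^2_{g_s}=|du|^2_{g_s}\le Cs|du|^2_{\omega_B}\le Cse^{C\lambda}|X_u|^2_\eta .$$
So we may take $\Lambda=Ce^{C\lambda}$. Since $v_s$ has a zero on $F$, the lemma follows. ∎

Put
$$T=s^{-1/4},\qquad\lambda_T=\min(\lambda,T),\qquad\eta_s=\min\{1,\,2(1-\lambda_T/T)\}.$$
The cutoff $\eta_s$ vanishes near $\Pi^{-1}\Sigma$. All our error terms will be controlled by
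$$\Xi_s=\delta_s1_{\{\lambda<T\}}+|d\eta_s|^2_{g_s}+1_{\{\lambda>T/2\}} .$$

**Lemma 5.2.** *For every $q\in M$, $\operatorname{avg}_{\mathbb B(q,1)}\Xi_s\le Cs^{1/4}|\log s|$.*

*Proof.* Choose $A=C\sqrt s$ such that $|v_s|\le A$ on $\{\lambda\le3T\}$. On this set define
$$f=\max\{-v_s-2A\lambda/T,\ -4A\}.$$
The first entry is the larger one on $\{\lambda\le T\}$, and the second is the larger one near $\{\lambda=3T\}$. Extend $f$ to $M$ by $-4A$.

By (2.1), $0\le\Delta\lambda\le Cs$ on $M^\circ$. Hence $|f|\le4A$, and weakly on $M$,
$$\Delta f\ge\delta_s1_{\{\lambda<T\}}-Cs .$$
Integration against $\chi_q$ bounds the average of the first term of $\Xi_s$ by $C\sqrt s$.

Next let $u=(T-\lambda_T)^2-T^2$. Then $|u|\le2T\lambda$ and $\Delta u\ge|d\lambda_T|^2-CsT$. Integration against $\chi_q$ and (2.2) give
$$\operatorname{avg}_{\mathbb B(q,1)}|d\lambda_T|^2\le CT|\log s| .$$
This bounds the second term. For the third, $\mu(\lambda>T/2)\le Ce^{-cT}$, while unit balls have measure at least $cs^{2n}$. ∎

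Now fix $b$ and use the notation of Section 4. Put $\Psi_s=v_s-sv_1$ and $P_s=\Psi_s+c_s\phi$.

**Lemma 5.3.** *The function $P_s$ extends smoothly to $U$, and*
$$\kappa_s=s\kappa_1+i\partial\bar\partial P_s,\qquad|P_s-\phi/s|\le Cs|\log s|^2,\qquad g_s\le e^{C|\log s|^2}g_1 .$$

*Proof.* Proposition 3.1 gives
$$\kappa_s=s\kappa_1+c_s\omega_G+i\partial\bar\partial\Psi_s\quad\text{on }M^\circ .\tag{5.1}$$
On each fibre, $\Psi_s$ has a zero and differs from the function $\varphi_s$ of (3.4) by a constant. So $\Psi_s$ is bounded for fixed $s$. Thus $P_s$ differs from a smooth potential of $\kappa_s-s\kappa_1$ by a bounded pluriharmonic function, and it extends smoothly.

Lemma 5.1 gives $|\Psi_s|\le Cs\lambda^2$. By (5.1), $-\Psi_s$ extends to a $\kappa_s$-plurisubharmonic function on $M$. Apply (2.3) with $r=\sqrt s$, and then (2.2). This gives $\Psi_s\ge-Cs|\log s|^2$.

For the upper bound, work in a monomial chart. There $P_s+Cs|y|^2$ is plurisubharmonic and $\phi$ is Lipschitz. The mean of $\lambda^2$ on any Euclidean ball of radius $s^2$ is at most $C|\log s|^2$. The submean inequality on such balls gives $P_s\le c_s\phi+Cs|\log s|^2$. Covering $B$ by finitely many neighbourhoods, we obtain
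$$|\Psi_s|\le Cs|\log s|^2\quad\text{on }M^\circ .$$
This proves the estimate for $P_s$.

Finally, let $u=\operatorname{tr}_{\kappa_s}\kappa_1=\operatorname{tr}_{\kappa_1}\kappa_s$. The traces agree because the relative eigenvalues come in reciprocal pairs. The Chern–Lu inequality gives $\Delta\log u\ge-Au$, and (5.1) gives $\Delta\Psi_s\le2n-su$. For $0<\epsilon<1$, the function
$$\log u-(A+1)\Psi_s/s-\epsilon\lambda$$
attains its maximum on $M^\circ$, and $u\le C/s$ at that point. Letting $\epsilon\to0$ gives $\log u\le C|\log s|^2$ everywhere. ∎

Next we turn potential bounds into distance bounds, following an idea used by Y. Li [Li1]. Put $\epsilon_s=\sqrt s|\log s|^3$.

**Lemma 5.4.** *Let $\gamma$ be a disc in $U$ with $|\gamma'|_{g_1}\le C$. Suppose $P_s\circ\gamma$ is within $Cs|\log s|^2$ of an $A$-Lipschitz function. Then $0$ and $1$ are joined in the disc by a path of $\gamma^*g_s$-length at most $C(\sqrt A+\epsilon_s)$.*

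*Proof.* Write $\gamma^*g_s=f|dt|^2$. For $t_0\in\{0,1\}$ and $r\le1$, integrate $\gamma^*\kappa_s$ against a cutoff at scale $r$ and use Lemma 5.3. This gives
$$\int_{|t-t_0|<r}f\le C\min\big\{Ar+s|\log s|^2,\ r^2e^{C|\log s|^2}\big\}.$$
The mean length of the broken lines $0\to\frac12+iy\to1$, $|y|\le\frac12$, is at most
$$C\sum_{t_0}\int_{|t-t_0|<1}\frac{\sqrt f}{|t-t_0|}\le C\sum_{t_0}\sum_{j\ge0}\Big(\int_{|t-t_0|<2^{-j}}f\Big)^{1/2}.$$
Use the first bound for $j\le C'|\log s|^2$ and the second for larger $j$, where $C'$ is large. ∎

**Proof of Theorem C.** The potential estimate is Lemma 5.1. For the diameter, take a finite atlas on a resolution of $F_b$. Since $F_b$ is connected, any two of its points are joined by a chain of boundedly many discs in $F_b$ with bounded derivatives. We may take these discs to be images of linear discs in the atlas. On $F_b$ we have $|P_s|\le Cs|\log s|^2$ by continuity. Apply Lemma 5.4 with $A=0$ to each disc. ∎

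Fix $q_b\in F_b$, and put $\mu_b=\mu(\mathbb B(q_b,1))$.

**Lemma 5.5.** *After shrinking $D$, we have*
$$d_{g_s}(q_b,q)\le C\big(\sqrt{\phi(q)/s}+\epsilon_s\big)\qquad(q\in U^\circ),\tag{5.2}$$
$$\sup_{\mathbb B(q_b,r)}\phi/s\le C(r^2+\epsilon_s^2)\qquad(0<r\le cs^{-1/2}).\tag{5.3}$$
*Consequently*
$$N_{b,s}\asymp\int_Ue^{-\phi/s}d\mu\asymp\mu_b,\qquad\int_U\Xi_se^{-\phi/s}d\mu=o(\mu_b).\tag{5.4}$$

*Proof.* For (5.2), apply Lemma 5.4 to the disc of Proposition 4.1(d), and use Theorem C.

For (5.3), note that $\mathbb B(q_b,4r)\subset U$ by (2.1). The function $P_s+C\epsilon_s^2$ is nonnegative, has Laplacian at most $2n$, and is $O(\epsilon_s^2)$ at $q_b$. So (2.4) and Lemma 5.3 bound the average of $\phi/s$ on $\mathbb B(q_b,2r)$ by $C(r^2+\epsilon_s^2)$. Since $\phi$ extends plurisubharmonically to $U$, (2.3) bounds its supremum.

The lower bounds in (5.4) follow from (5.3). For the upper bounds, (5.2) gives $e^{-\phi/s}\le Ce^{-cd(q_b,\cdot)^2}$. Sum over a cover by unit balls with bounded overlap, using Bishop–Gromov and Lemma 5.2. ∎

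## 6. Proof of Theorems A and B

Choose disjoint neighbourhoods $U_b$ as above for the finitely many resonant points. Write $N_b=N_{b,s}$.

**Proposition 6.1 (existence).** *For each $b\in BS(L)$ there is $\sigma_b\in\mathcal H_s$ with*
$$\|\sigma_b-N_b^{-1/2}1_{U_b}\Gamma\|_{L^2}\to0,$$
*where $\Gamma$ is the section of Lemma 4.3.*

*Proof.* Let $\chi$ be a fixed cutoff on the base, supported in $D$ and equal to $1$ near $b$. Then $\chi\eta_s\Gamma$ is a Lipschitz section on $M$. By Lemma 4.3, (3.7), (2.1) and (5.4),
$$\|\bar\partial_{J_s}(\chi\eta_s\Gamma)\|^2\le C\int_{U_b}(\Xi_s+s)e^{-\phi/s}d\mu=o(N_b).$$
Also $\|(1_{U_b}-\chi\eta_s)\Gamma\|^2=o(N_b)$, by (5.4) and Proposition 4.1(b). Now apply (2.6). ∎

**Proposition 6.2 (sampling).** *Uniformly for $\sigma\in\mathcal H_s$ with $\|\sigma\|=1$,*
$$\sum_{b\in BS(L)}N_b|\sigma(q_b)|^2=1+o(1),\qquad N_b^{1/2}\operatorname{osc}_{F_b}(\sigma/\zeta_b)=O(\epsilon_s)\quad(b\in BS(L)).$$

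*Proof.* **Step 1: passage to the semi-flat metric.** Lemma 5.2 and (2.5), summed over unit balls, give
$$\int_M\Xi_s\big(|\sigma|^2+|\nabla\sigma|^2\big)=o(1),\qquad\int_M|\nabla\sigma|^2\le C .$$
By (3.7),
$$\int_{\lambda<T}|\nabla\sigma|^2_{\rm sf}\le C,\qquad\int_{\lambda<T}|\bar\partial^{\rm sf}\sigma|^2_{\rm sf}=o(1),\qquad\int_{\lambda>T/2}|\sigma|^2=o(1).\tag{6.1}$$

**Step 2: localization.** Expand $\sigma$ in Fourier series on each fibre. On $\{\lambda<T\}$, (4.5) shows that every mode $\xi\ne0$ has semi-flat eigenvalue at least $cs^{-3/4}$. Near a nonresonant point there are no other modes. By (6.1) and compactness,
$$\int_{M\setminus\bigcup U_b}|\sigma|^2=o(1).\tag{6.2}$$

Now fix a resonant point $b$. Write $\sigma=f\mathbf e$ locally over $D^\circ$, and put $\sigma^0=f^{\rm av}\mathbf e$. This is independent of the frame, which is unique up to a constant phase. It is the mode with eigenvalue $\|x\|^2/s\asymp\phi/s$. Therefore
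$$\|\sigma-\eta_s\sigma^0\|_{L^2(U_b)}=o(1),\qquad\int_{U_b\cap\{\lambda<T\}}(\phi/s)|\sigma^0|^2\le C.\tag{6.3}$$
Fix $R\ge1$ and put $\mathbb B_R=\mathbb B(q_b,R)$. By (5.2),
$$\int_{U_b\setminus\mathbb B_R}|\sigma|^2\le CR^{-2}+o(1).\tag{6.4}$$

**Step 3: the profile.** Consider the fibrewise constant function $u=\eta_s|\sigma^0|e^{\phi/s}$. We claim that
$$\int_{\mathbb B_R}|du|^2_{g_s}=o(1).$$

By Lemma 5.5, up to null sets,
$$\mathbb B_R\subset A_R:=\{\phi\le CR^2s\}\subset\mathbb B(q_b,C'R).$$
The set $A_R$ is a union of fibres. On it, (2.5) and volume doubling give $|\sigma|^2\le C_R/\mu_b$, and hence $|\sigma^0|^2\le C_R/\mu_b$. By Lemma 5.2, the term in $du$ containing $d\eta_s$ contributes $o(1)$.

For the other term, write $\sigma^0=F\Gamma$ with $F=f^{\rm av}e^{\phi/s}$. Functions on the base Poisson commute, so $|dF|^2_{\rm sf}=2|\bar\partial^{\rm sf}F|^2_{\rm sf}$. In the frame $\mathbf e$, the operator $\bar\partial^{\rm sf}$ commutes with averaging. Using (3.5), Lemma 4.3 and (6.1), we get
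$$\int_{A_R\cap\{\lambda<T\}}\big|d|F|\big|^2_{g_s}\le C_R\int_{A_R\cap\{\lambda<T\}}|\bar\partial^{\rm sf}\sigma^0|^2_{\rm sf}\le C_R\int_{\lambda<T}|\bar\partial^{\rm sf}\sigma|^2_{\rm sf}=o(1).$$
This proves the claim.

The Poincaré inequality on $\mathbb B_R$ and (6.3) now give a constant $m\ge0$ such that
$$\big\||\sigma|-me^{-\phi/s}\big\|_{L^2(\mathbb B_R)}=o(1),\qquad m^2\mu_b\le C_R .$$

To identify $m$, fix $0<r<1$. The ball $\mathbb B(q_b,r)$ has measure at least $r^{4n}\mu_b$. On it, (2.5) and (5.3) give
$$|\sigma|=|\sigma(q_b)|+O(r\mu_b^{-1/2}),\qquad e^{-\phi/s}=1+O(r^2)+o(1).$$
Thus $\mu_b^{1/2}\big|m-|\sigma(q_b)|\big|\le C_Rr+o(1)$. Since $r$ is arbitrary, this quantity tends to zero. Hence
$$\int_{\mathbb B_R}|\sigma|^2=|\sigma(q_b)|^2\int_{\mathbb B_R}e^{-2\phi/s}+o(1).$$

By (5.2) and (5.4), the last integral is $N_b+O(R^{-2}\mu_b)$. Also $|\sigma(q_b)|^2\le C/\mu_b$. Combine this with (6.2) and (6.4), let $s\to0$, and then let $R\to\infty$. We obtain
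$$\sum_{b\ \rm resonant}N_b|\sigma(q_b)|^2=1+o(1).\tag{6.5}$$

**Step 4: restriction to $F_b$.** By Theorem C and (2.5), $|\nabla\sigma|\le CN_b^{-1/2}$ on $F_b$. Consider the discs in $F_b$ used to prove Theorem C. The pullback of $L$ to each disc is flat, so parallel transport from $0$ to $1$ does not depend on the path. Using the short path of Lemma 5.4, we see that $\sigma(\gamma(1))$ differs from the parallel transport of $\sigma(\gamma(0))$ by $O(\epsilon_sN_b^{-1/2})$.

If $b\in BS(L)$, this proves the oscillation estimate.

If $b\notin BS(L)$, some closed chain of these discs based at $q_b$ has nontrivial holonomy. Otherwise parallel transport would define a unit section on $F_b$ whose pullback to the resolution is parallel, and $b$ would be Bohr–Sommerfeld. Such a chain is independent of $s$. Going around it gives $N_b^{1/2}|\sigma(q_b)|=O(\epsilon_s)$. These points can therefore be removed from (6.5). ∎

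**Proof of Theorem A.** Finiteness is Lemma 4.2. The sections $\sigma_b$ of Proposition 6.1 are asymptotically orthonormal, so $\dim\mathcal H_s\ge\#BS(L)$ for small $s$. Proposition 6.2 gives the reverse inequality. Since $\dim\mathcal H_s$ is independent of $s$, equality holds at $s=1$. For $L^k$, replace $g_1$ by $kg_1$. ∎

**Proof of Theorem B.** Define
$$E_s:\mathcal H_s\to\mathbb C^{BS(L)},\qquad(E_s\sigma)_b=N_b^{1/2}\operatorname{avg}_{F_b}(\sigma/\zeta_b).$$
Proposition 6.2 says that $E_s^*E_s=1+o(1)$. The two spaces have the same dimension, so $E_sE_s^*=1+o(1)$ as well.

Let $\mathbf 1_b$ denote the standard basis vectors. The vector $E_s^*\mathbf 1_b$ is a positive multiple of the Lagrangian state of $F_b$. This proves (1), and shows that $E_s\vartheta_{b,s}\to\mathbf 1_b$. The oscillation estimate of Proposition 6.2 then gives (3).

For $b'\ne b$, the section $\sigma_b$ has $L^2$-norm $o(1)$ on $U_{b'}$. By (2.5) and (5.4), $(E_s\sigma_b)_{b'}=o(1)$. Since $|E_s\sigma_b|\to1$, the vector $E_s\sigma_b$ equals a phase times $\mathbf 1_b$, up to $o(1)$. Thus $\vartheta_{b,s}$ equals a phase times $\sigma_b$, up to $o(1)$ in $L^2$. Proposition 6.1 now gives (2). ∎

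**Remark.** Proposition 6.2 also gives the norm formula
$$\|\sigma\|^2=(1+o(1))\sum_{b\in BS(L)}N_{b,s}\operatorname{avg}_{F_b}|\sigma|^2\qquad(\sigma\in\mathcal H_s).$$
For $b\in B^\circ$, Laplace's method gives $N_{b,s}\sim\pi^n\operatorname{vol}_{g_s}(F_b)$. In our normalization, $\pi^n$ is the constant in Tiba's lower bound. So in this limit the analogue of his inequality becomes an equality for every holomorphic section, once all Bohr–Sommerfeld fibres are included.
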